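# The Integral Geometric Satake Equivalence in Mixed Characteristic with Wild Ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over the ring of integers of a $p$-adic field with algebraically closed residue field, and let $T$ be a maximal torus. To each multiplicative local system $\chi$ on $L^+T$ of finite order prime to $\ell$ we attach a Satake category of $\chi$-equivariant perverse sheaves on the Witt vector loop group. We prove that, with integral or modular coefficients, it is monoidally equivalent to the category of representations of the connected centralizer of $\chi$ in the dual group. There is no restriction on $G$, on $p$, or on the conductor of $\chi$. The case of trivial $\chi$ is Yu's integral geometric Satake equivalence.

## 1. Introduction

### 1.1 Main Result

Let $k$ be an algebraically closed field of characteristic $p$, let $F$ be a totally ramified finite extension of $W(k)[1/p]$, and let $\mathcal O$ be its ring of integers. Let $G$ be a connected reductive group over $\mathcal O$ with split maximal torus $T$. Fix a finite field $\mathbb F$ of characteristic $\ell\ne p$ and put $\Lambda=W(\mathbb F)$. Yu [Yu] proved that
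$$P_{L^+G}(Gr_G,\Lambda)\simeq \operatorname{Rep}_\Lambda(\hat G)$$
as monoidal categories. Here $\hat G$ is the centralizer of the trivial Langlands parameter. We extend the theorem to parameters with values in $\hat T$, with arbitrary wild ramification.

Let $\chi$ be a multiplicative rank one $\Lambda$-local system on $L^+T$ of finite order prime to $\ell$. By geometric class field theory [Se], it corresponds to a homomorphism $\operatorname{Gal}(\bar F/F)\to\hat T(\Lambda)$. Its connected centralizer $\hat H\subset \hat G$ is the split reductive group with maximal torus $\hat T$ whose roots are the coroots $\alpha^\vee$ of $G$ with $(\alpha^\vee)^*\chi$ trivial.

The local system $\chi$ extends to a subgroup $J\subset LG$ containing each root group from about half the conductor of $(\alpha^\vee)^*\chi$ onward. Each dominant weight $\lambda$ of $\hat H$ gives a $(J,\chi)$-biequivariant intersection complex $\mathrm{IC}_\lambda$ on $LG$. The **Satake category** $\mathrm{Sat}_\chi(\Lambda)$ is the Serre subcategory generated by these sheaves, and $\mathrm{Sat}_\chi(\mathbb F)$ consists of its objects killed by $\ell$. The product $\star$ is the top perverse cohomology of convolution.

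**Theorem 1.1.** *For every $G$, $p$ and $\chi$ as above, there are monoidal equivalences*
$$\mathrm{Sat}_\chi(\Lambda)\simeq\operatorname{Rep}_\Lambda(\hat H),\qquad \mathrm{Sat}_\chi(\mathbb F)\simeq\operatorname{Rep}_{\mathbb F}(\hat H),$$
*where $\operatorname{Rep}$ denotes representations on finitely generated modules.*

When the centralizer is a Levi subgroup, the Satake category is a full equivariant category.

**Corollary 1.2.** *Suppose that the centralizer of $\chi$ in $\hat G$ is the dual $\hat L$ of a Levi subgroup $L\subset G$. Then $\chi$ extends to a subgroup $K\subset LG$ with $K\cap LL=L^+L$ such that the monoidal category of all $(K,\chi)$-biequivariant perverse sheaves on $LG$ is equivalent to $\operatorname{Rep}(\hat L)$, over $\Lambda$ and over $\mathbb F$.*

For trivial $\chi$ we have $K=L^+G$, and this is Yu's theorem. Our proof uses his theorem only in semisimple rank one.

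Theorem 1.1 also covers centralizers that are not Levi subgroups. For example, a wild quadratic character of $Sp_{2n}$ with $p=2$ gives $\hat H=SO_{2n}$, and a wild cubic character of $G_2$ with $p=3$ gives $\hat H=SL_3$.

Yu's theorem builds on [MV] and [Zh2], and was also obtained by Fargues and Scholze [FS]. It has since been extended to ramified groups and motivic coefficients [vdH]. Parahoric Hecke categories in equal and mixed characteristic have been compared in [Ba], [YZ] and [BC], and [YZ] allows tame monodromy. These extensions concern depth zero.

The closest earlier work is the following.

- The groups $J$ are geometric forms of Roche's types [Ro]. He computed their Hecke algebras under restrictions on $p$.
- Kamgarpour and Schedler proved the analogue of Corollary 1.2 for functions under such restrictions [KS1], and geometrized the case of regular characters in equal characteristic [KS2]. Xia [Xi] compared certain deeper level Hecke categories with affine Hecke categories, also in equal characteristic.
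- For tame characters, endoscopic equivalences of Hecke categories are due to Lusztig and Yun [LY] and to Dhillon, Li, Yun and Zhu [DLYZ], with modular versions by Sandvik [Sa].

To our knowledge, the wild case of Theorem 1.1 is new. We do not treat non-abelian parameters or the derived category.

We now describe the strategy. There is no fusion product at our disposal, the space $LG/J$ is usually not ind-proper, and $G$ need not have a subgroup dual to $\hat H$. We therefore let $J$ vary with a point of the apartment and cross one wall at a time. This is a sheaf version of an argument of Howlett and Lehrer [HL]; compare [Da] for $p$-adic groups. It expresses the weight functors through the folded galleries [GL] of the group dual to $\hat H$, which gives their exactness and a bound on their size. Equivariant localization, as in [Zh1], makes the total weight functor monoidal. Levi subgroups of rank one then provide Chevalley generators, and the size bound forces the relations among them.

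### 1.2 Organization of the paper

In §2 we construct the flag varieties of level $\chi$ and find the orbits that support sheaves. The Satake category is defined in §3. In §4 we study weight functors and convolution, and in §5 we bound the endomorphisms of the total weight functor. Its monoidal structure is constructed in §6. In §7 we describe the Satake category by a bialgebra, which we identify in §8.

### 1.3 Notations

All spaces are perfect, all sheaves are constructible with bounded support, and Tate twists are ignored. Put $E=\Lambda[1/\ell]$. Let $\varpi$ be a uniformizer of $F$ and $v$ the valuation with $v(\varpi)=1$. We also write $T$ for the Teichmüller torus in $L^+T$. All Borel and Levi subgroups contain $T$.

Let $X=X_*(T)$, let $\Phi$ be the root system, and let $u_\alpha$ be Chevalley root homomorphisms. Put $\chi_\alpha=(\alpha^\vee)^*\chi$ and $\Phi_H=\{\alpha:\chi_\alpha\text{ is trivial}\}$. Let $H$ be the split group dual to $\hat H$, with Weyl group $W_H$. Fix positive roots $\Phi_H^+$ and put $N=|\Phi_H^+|$. Let $V_\lambda$ be the irreducible $\hat H_E$-module of highest weight $\lambda$.

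Put $\widetilde W=X\rtimes W$ and $\widetilde W_H=X\rtimes W_H$. Let $\widetilde W_\chi\supset\widetilde W_H$ be the stabilizer of $\chi$ in $\widetilde W$. We choose representatives $\dot w\in G(F)$, taking $\varpi^\nu$ for $\nu\in X$. The element $\varpi^\nu$ acts on $X_{\mathbb R}$ by translation by $-\nu$.

## 2. Mixed Characteristic Affine Flag Varieties of Level $\chi$

In this section we construct the groups $J_x$, compare them for adjacent chambers, and deduce which double cosets support sheaves.

Let $d_\alpha$ be the least $d\ge0$ such that $\chi_\alpha$ is trivial on $1+\varpi^{d+1}\mathcal O$.

**Lemma 2.1.** *Suppose that $u_\gamma(Ca^ib^j)$, with $\gamma=i\alpha+j\beta$, occurs in Chevalley's formula for $[u_\alpha(a),u_\beta(b)]$. Then $d_\gamma\le\max(d_\alpha,d_\beta)+2v(C)$.*

*Proof.* We have $\gamma^\vee=(i|\alpha|^2\alpha^\vee+j|\beta|^2\beta^\vee)/|\gamma|^2$. By inspection in rank two, the coefficients are integers unless $\alpha,\beta$ are short and $\gamma$ is long. In that case $C=\pm|\gamma|^2/|\alpha|^2$. Thus $C\gamma^\vee\in\mathbb Z\alpha^\vee+\mathbb Z\beta^\vee$ in all cases.

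It follows that $\chi_\gamma^C$ is trivial on $1+\varpi^{m+1}\mathcal O$, where $m=\max(d_\alpha,d_\beta)$. The $C$-th power map is an isomorphism from $1+\varpi^{m+1+v(C)}\mathcal O$ onto $1+\varpi^{m+1+2v(C)}\mathcal O$, which proves the claim. ∎

For $x\in X_{\mathbb R}$ put
$$f_x(\alpha)=\lceil d_\alpha/2-\langle\alpha,x\rangle\rceil,\qquad U_{\alpha,x}=u_\alpha(\varpi^{f_x(\alpha)}\mathcal O).$$
The hyperplanes on which some $d_\alpha/2-\langle\alpha,x\rangle$ is an integer are the *walls*. Those with $\alpha\in\Phi_H$ are the *$H$-walls*; they are the affine root hyperplanes of $H$. A point on no wall is *generic*. For generic $x$ we have $f_x(\alpha)+f_x(-\alpha)=d_\alpha+1$.

**Proposition 2.2.**

1. *Let $x$ be generic. For any positive system, multiplication identifies $\prod_{\alpha<0}U_{\alpha,x}\times L^+T\times\prod_{\alpha>0}U_{\alpha,x}$ with a subgroup $J_x$ that is independent of the positive system. The pullback of $\chi$ to $J_x$ is multiplicative.*
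2. *Let $M$ be a Levi subgroup with $\Phi_M\subset\Phi_H$. Suppose that the walls through $x_0$ are exactly the $\ker\alpha$ for $\alpha\in\Phi_M$. Then $K_{x_0}=L^+M\cdot J_x$ is a group, the same for all generic $x$ near $x_0$, and $\chi$ extends multiplicatively to it.*

*Proof.* (1) By Lemma 2.1, for $\beta\neq-\alpha$ the commutators of $U_{\alpha,x}$ and $U_{\beta,x}$ lie in $\prod U_{i\alpha+j\beta,x}$. So the two products $U_x^\pm$ are groups.

Take points in a perfect ring, and let $T'$ be the abstract group generated by the $\alpha^\vee(1+\varpi^{d_\alpha+1}\mathcal O)$. A computation in $SL_2$ gives $U_{-\alpha,x}T'U_{\alpha,x}=U_{\alpha,x}T'U_{-\alpha,x}$. Hence $U_x^-T'U_x^+$ does not change when the positive system is changed by a simple reflection. It is therefore stable under left multiplication by every $U_{\alpha,x}$, so it is a group. It is normalized by $L^+T$, which gives $J_x$.

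The projection to $L^+T$ is a homomorphism modulo $T'$. At the generic point of $J_x\times J_x$ this shows that the pullback of $\chi$ along multiplication is $\chi\boxtimes\chi$. By normality the same holds everywhere.

(2) Write $M=(M_{sc}\rtimes T)/T_{sc}$. As $\chi$ is trivial on $L^+T_{sc}$, it extends to $L^+M$. Taking it trivial on $\varpi^X$, it even extends to $LM$.

Let $P$ be a parabolic with Levi $M$. The groups $U^\pm_{P,x}=J_x\cap LU_P^\pm$ are the same for all nearby $x$. They are normalized by the Iwahori subgroups $J_x\cap LM$, which generate $L^+M$. Since $U^+_{P,x}U^-_{P,x}\subset J_x$, the set $U^-_{P,x}\,L^+M\,U^+_{P,x}$ is a group. Its projection to $L^+M$ is $L^+M$-biequivariant. So multiplicativity of the pullback of $\chi$ need only be checked on $U^+_{P,x}\times U^-_{P,x}$, where it follows from (1). ∎

We have $\dot wJ_x\dot w^{-1}=J_{wx}$ for $w\in\widetilde W_\chi$, compatibly with $\chi$. Each $J_x$ lies in an Iwahori subgroup $I$, and $LG/J_x\to LG/I$ is a bundle with fibre the affine space $I/J_x$.

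For generic $x,y$, let $\mathcal D_{x,y}$ be the derived category of complexes on $LG$ that are $(J_x,\chi)$-equivariant on the left and $(J_y,\chi)$-equivariant on the right. We regard them as twisted complexes on $LG/J_y$, which fixes the perverse t-structure. Convolution $*$ is defined using $!$-pushforward. Every construction below has a mirror image with left and right exchanged.

A point of $G(F)$ is *relevant* if some object has a nonzero stalk there. If $\dot w$ is relevant, then $w\in\widetilde W_\chi$ by $L^+T$-equivariance. For such $w$, the orbit $J_x\dot wJ_y/J_y$ is an affine space with connected stabilizer. Its dimension $n(x,wy)$ is the number of walls between $x$ and $wy$. Define the *normalized stalk*
$$\sigma_w(\mathcal F)=\mathcal F_{\dot w}[-n(x,wy)].$$

Let $x,x'$ lie in adjacent chambers, with $f_{x'}(\alpha)=n=f_x(\alpha)-1$. Put $u(a)=u_\alpha([a]\varpi^n)$, and let $s$ be the reflection in the common wall. Averaging over $J_{x'}/(J_x\cap J_{x'})=\mathbb A^1$ defines $\mathrm{Av}:\mathcal D_{x,y}\to\mathcal D_{x',y}$, with
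$$(\mathrm{Av}\,\mathcal F)_g=R\Gamma_c(\mathbb A^1,\ a\mapsto\mathcal F_{u(a)g})[1].$$

**Lemma 2.3.** *Let $\mathcal F\in\mathcal D_{x,y}$, $w\in\widetilde W_\chi$ and $z=wy$.*

1. *If $z$ is on the side of $x'$, then $u(a)\dot w\in\dot wJ_y$, and $\mathcal F$ is constant along this line.*
2. *If $z$ is on the side of $x$ and $d_\alpha>0$, then $u(a)\dot w$ is irrelevant for $a\ne0$.*
3. *If $z$ is on the side of $x$ and $d_\alpha=0$, then $u(a)\dot w\in J_x\dot s\dot wJ_y$ for $a\neq0$. The restriction of $\mathcal F$ to this $\mathbb G_m$ is $\chi_\alpha\otimes\mathcal F_{\dot s\dot w}$.*

*Consequently $\sigma_w(\mathrm{Av}\,\mathcal F)=\sigma_w(\mathcal F)$, unless the wall is an $H$-wall and $z$ is on the side of $x$. In that case there is a triangle*
$$\sigma_{sw}(\mathcal F)\otimes(\Lambda\oplus\Lambda[-1])\to\sigma_w(\mathrm{Av}\,\mathcal F)\to\sigma_w(\mathcal F).\tag{2.1}$$

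*Proof.* In (1) we have $u(a)\in J_z$. Otherwise put $c=[a]\varpi^n$ with $a\neq0$, and note that $u_{-\alpha}(b)\in J_x\cap J_z$ for $b\in\varpi^{d_\alpha-n}\mathcal O$.

If $d_\alpha>0$, then
$$u_\alpha(c)u_{-\alpha}(b)u_\alpha(-c)=u_{-\alpha}\Big(\frac b{1+cb}\Big)\,\alpha^\vee(1+cb)\,u_\alpha\Big(\frac{-c^2b}{1+cb}\Big)\in J_x .$$
These elements form a connected subgroup of the stabilizer of $u(a)\dot wJ_y$. The two equivariance conditions differ on it by $\chi_\alpha(1+cb)$, which is nontrivial of order $p$. This proves (2).

If $d_\alpha=0$, then $u_\alpha(c)=u_{-\alpha}(c^{-1})\,\alpha^\vee([a])\dot s\,u_{-\alpha}(c^{-1})$ for a suitable $\dot s$. This proves (3).

Finally, $R\Gamma_c(\mathbb G_m,\chi_\alpha)$ is $\Lambda[-1]\oplus\Lambda[-2]$ if $\chi_\alpha$ is trivial, and it vanishes otherwise because the order of $\chi$ is prime to $\ell$. For an $H$-wall with $z$ on the side of $x$ we have $n(x,sz)=n(x',z)=n(x,z)+1$. The last assertion follows. ∎

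**Lemma 2.4.** *The functor $\mathrm{Av}$ kills no nonzero object. If the wall is not an $H$-wall, it is a t-exact equivalence, with inverse the averaging functor in the opposite direction.*

*Proof.* Suppose that the wall is not an $H$-wall. The composite of the two averaging functors is convolution with its value on the unit of $\mathcal D_{x,x}$. This value is supported on $\bigcup_aJ_xu(a)J_x$. By Lemma 2.3 it has the same stalks as the unit, so it is the unit. Both functors are built from a smooth pullback and a $!$-pushforward along an affine morphism, so both are left t-exact. Being mutually inverse, they are t-exact.

For an $H$-wall, pull back $\mathcal F$ along an orbit map of the parahoric subgroup of $LSL_2$ attached to the wall. This gives a complex $\mathcal K$ on $\mathbb P^1$. If $\mathrm{Av}\,\mathcal F=0$, then $R\Gamma_c(\mathbb P^1\setminus\{t\},\mathcal K)=0$ for all $t$. So $R\Gamma(\mathcal K)\to\mathcal K_t$ is always an isomorphism. Then $\mathcal K$ is constant, and hence zero. ∎

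**Proposition 2.5.** *Every relevant point lies in $J_x\dot wJ_y$ for some $w\in\widetilde W_\chi$.*

*Proof.* Fix a Borel subgroup with unipotent radical $U$. Move $x$ and $y$ to infinity along general dominant rays, crossing one wall at a time, alternately on the left and on the right. Call the resulting pairs $(x_i,y_i)$. The groups $U^+_{x_i}$ and $U^+_{y_i}$ exhaust $U(F)$, while $U^-_{x_i}$ and $U^-_{y_i}$ shrink to $1$.

Let $g_i$ be relevant for $(x_i,y_i)$, and say that the next step is on the left. Apply Lemma 2.4 to a nonzero sheaf extended by zero from the double coset of $g_i$. Since $J_{x_{i+1}}J_{x_i}=J_{x_{i+1}}U^-_{x_i}$, we find $g_{i+1}\in U^-_{x_i}g_i$ that is relevant for $(x_{i+1},y_{i+1})$.

Starting from a relevant $g_0$, we obtain a sequence converging in $G(F)$. Its limit $g$ lies in $U^-_{x_i}g_iU^-_{y_i}$ for all $i$, so it is relevant at every stage. By the Bruhat decomposition, $g\in U(F)N_G(T)(F)U(F)$. Hence $g\in J_{x_i}\dot wJ_{y_i}$ for some $w$ and all large $i$.

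Now descend on $i$. If $g\in J_{x_{i+1}}\dot wJ_{y_i}$, then $w\in\widetilde W_\chi$ and $g\in J_{x_i}u(a)\dot wJ_{y_i}$ for some $a$. As $g$ is relevant at stage $i$, Lemma 2.3 puts it in the double coset of $w$ or of $sw$. Steps on the right are the same. At $i=0$ we obtain the claim for $g$, and so for $g_0$. ∎

## 3. The Satake Category

In this section we define the Satake category and show that its objects are equivariant along the walls of $H$ through the origin.

Let $\mathbf a$ be the alcove $\{-1<\langle\alpha,x\rangle<0\text{ for }\alpha\in\Phi_H^+\}$. Fix a generic $x\in\mathbf a$, and put $J=J_x$, $Fl=LG/J$ and $\mathcal D=\mathcal D_{x,x}$. For $w\in\widetilde W_\chi$, let $\Delta_w$, $\nabla_w$ and $\mathrm{IC}_w$ be the $!$-, $*$- and intermediate extensions of the rank one equivariant perverse sheaf on the orbit of $w$. All three are perverse and torsion-free, since the orbit is affine.

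Let $n_H(w)$ be the number of $H$-walls between $x$ and $wx$. For $\lambda$ dominant for $H$, let $w_\lambda$ be the element of $W_H\varpi^\lambda W_H$ with the largest $n_H$. Put $\mathrm{IC}_\lambda=\mathrm{IC}_{w_\lambda}$.

**Definition 3.1.** The category $\mathrm{Sat}_\chi=\mathrm{Sat}_\chi(\Lambda)$ is the Serre subcategory of the perverse heart of $\mathcal D$ generated by the $\mathrm{IC}_\lambda$.

A gallery of chambers starting at $x$ is *short* if every $H$-wall that it crosses contains $0$. We *transport* a perverse sheaf along a short gallery as follows. At a wall that is not an $H$-wall, we apply $\mathrm{Av}$. At an $H$-wall, we require the sheaf to be equivariant under the group $K$ given by Proposition 2.2(2), and we restrict this equivariance to the next group $J_{x'}$. For such a sheaf, averaging in either direction is this restriction up to a shift.

**Lemma 3.2.** *Every $\mathcal F\in\mathrm{Sat}_\chi$ can be transported along every short gallery, on either side. Moreover,*
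$$\sigma_w(\mathcal F)\simeq\sigma_{w_\lambda}(\mathcal F)[n_H(w_\lambda)-n_H(w)]\qquad\text{for }w\in W_H\varpi^\lambda W_H.\tag{3.1}$$

*Proof.* Equivariance under $K$ means descent along a $\mathbb P^1$-bundle. This condition is stable under subquotients [BBD, 4.2.6], and under extensions because $H^1(\mathbb P^1)=0$. By Lemma 2.4 it therefore suffices to transport $\mathrm{IC}_\lambda$.

We claim that at each chamber $x'$ we obtain $\mathrm{IC}_w$, where $w\in W_Hw_\lambda$ is the element for which the most $H$-walls separate $x'$ from $wx$. At a wall that is not an $H$-wall, $\mathrm{Av}$ is an exact equivalence preserving normalized stalks. So it preserves $\Delta_w$ and its quotient $\mathrm{IC}_w$.

At an $H$-wall, the point $wx$ lies on the far side. Thus the orbit of $w$ is open in its $K$-orbit. The stabilizer $K\cap J_{wx}$ equals $J_{x''}\cap J_{wx}$, where $x''$ is the next chamber, and the two pullbacks of $\chi$ agree on it. So $\mathrm{IC}_w$ is the $K$-equivariant intersection complex of the $K$-orbit. This proves the claim.

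For each simple $\alpha\in\Phi_H^+$, transport $\mathcal F$ inside $\mathbf a$ to a chamber adjacent to $\ker\alpha$. This preserves normalized stalks, and equivariance identifies the stalks at $w$ and $s_\alpha w$. Doing the same on the right gives (3.1). ∎

## 4. Semi-Infinite Orbits and Weight Functors

In this section we compute the cohomology of semi-infinite orbits by crossing walls. We then define the weight functors and the product $\star$.

For a Borel subgroup $B$ with roots $\Phi_B$ and unipotent radical $U$, put
$$S^B_w=LU\dot wJ/J,\qquad C_w^B(\mathcal F)=R\Gamma_c(S^B_w,\mathcal F).$$
The twist is trivialized on $S_w^B$ by $\dot w$, because $\chi$ is trivial on root groups. The $S_w^B$ are the attracting loci of a regular dominant cocharacter. Braden's theorem [Br], [Ri] gives
$$C^B_w(\mathbb D\mathcal F)\simeq C_w^{B^-}(\mathcal F)^\vee,\tag{4.1}$$
where $\mathbb D\mathcal F$ has level $\chi^{-1}$. To apply the theorem to twisted sheaves, pull them back to $LG/J'$ for a small congruence subgroup $J'\subset J$.

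For $w\in\widetilde W_\chi$ put $h_B(w)=\sum_{\alpha\in\Phi_B}(f_{wx}(\alpha)-f_x(\alpha))$. Order $\widetilde W_\chi$ by declaring $w<sw$ whenever $s$ is the reflection in an $H$-wall that does not separate $x$ from $wx$.

Choose a general $B$-dominant ray $x_t$ starting at $x$. A *chain of length $r$* from $w$ to $w'$ consists of times $t_1>\dots>t_r$ at which the ray meets $H$-walls, with reflections $s_1,\dots,s_r$, such that
$$w<s_1w<\dots<s_r\cdots s_1w=w'.$$

**Lemma 4.1.** *The complex $C^B_w(\mathcal F)$ vanishes for $w\notin\widetilde W_\chi$. For $w\in\widetilde W_\chi$, the complex $C_w^B(\mathcal F)[h_B(w)]$ is an iterated extension of the complexes*
$$\sigma_{w'}(\mathcal F)\otimes(\Lambda\oplus\Lambda[-1])^{\otimes r},$$
*one for each chain from $w$, where $r$ is its length and $w'$ its endpoint.*

*Proof.* The composite $\mathrm{Av}_t$ of the averaging functors along the ray is averaging over $U^+_{x_t}/U^+_x$, shifted by the dimension $n$ of this space. For large $t$, the orbit $U^+_{x_t}\dot wJ/J$ contains $S_w^B\cap\operatorname{supp}\mathcal F$. So the stalk of $\mathrm{Av}_t\mathcal F$ at $\dot w$ is a shift of $C_w^B(\mathcal F)$, which gives the first claim.

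For $w\in\widetilde W_\chi$ and large $t$, this orbit has dimension $n(x_t,wx)=n+h_B(w)$. Hence $\sigma_w(\mathrm{Av}_t\mathcal F)=C_w^B(\mathcal F)[h_B(w)]$. Now apply Lemma 2.3 repeatedly. ∎

For a downward closed set $\Sigma\subset\widetilde W_\chi$, let $\mathcal D_\Sigma$ consist of the objects with $\sigma_w=0$ for $w\notin\Sigma$. An example is $\Sigma=\widetilde W_H$.

**Corollary 4.2.** *The category $\mathcal D_\Sigma$ contains $\nabla_w$ for $w\in\Sigma$, and it is stable under perverse truncation and perverse subquotients. If $w$ is maximal in $\Sigma$, the $!$- and $*$-restrictions to the orbit of $w$ agree on $\mathcal D_\Sigma$.*

*Proof.* If $w$ is maximal with $\sigma_w(\mathcal F)\neq0$, then $C_w^B(\mathcal F)\ne0$ by Lemma 4.1. Hence $\mathcal F\in\mathcal D_\Sigma$ if and only if $C_w^B(\mathcal F)=0$ for all $w\notin\Sigma$. By (4.1), duality preserves this condition. So $\mathcal D_\Sigma$ is generated by the $\nabla_w$ as well as by the $\Delta_w$, for $w\in\Sigma$.

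Let $w$ be maximal in $\Sigma$. Both restrictions kill $\mathcal D_{\Sigma\setminus\{w\}}$, and they agree on $\Delta_w$. So they agree on $\mathcal D_\Sigma$, and $\sigma_w$ respects perverse degrees there.

Given $\mathcal F\in\mathcal D_\Sigma$, choose a finite downward closed $\Sigma'$ such that $\mathcal D_{\Sigma'}$ contains $\mathcal F$ and the truncations, or the subobject and quotient, in question. A maximal element of $\Sigma'$ outside $\Sigma$ can be removed by the previous paragraph. Repeat until $\Sigma'\subset\Sigma$. ∎

**Lemma 4.3.** *Let $\mathcal F\in\mathcal D_{\widetilde W_H}$ be perverse. Suppose that, for each simple $\alpha\in\Phi_H^+$ and on each side, $\mathcal F$ becomes equivariant for the wall $\ker\alpha$ after transport along some gallery inside $\mathbf a$. Then $\mathcal F\in\mathrm{Sat}_\chi$. Moreover, duality takes $\mathrm{Sat}_\chi(\mathbb F)$ to $\mathrm{Sat}_{\chi^{-1}}(\mathbb F)$.*

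*Proof.* The hypothesis passes to subquotients and implies (3.1). Let the orbit of $w$ be open in the support. By (3.1) and perversity, $w=w_\lambda$ for some $\lambda$. The intermediate extension of the restriction of $\mathcal F$ to this orbit is a quotient of a sum of copies of $\mathrm{IC}_\lambda$. The remaining subquotients of $\mathcal F$ have smaller support, so we conclude by induction.

The same argument shows that the simple objects of $\mathrm{Sat}_\chi(\mathbb F)$ are the intersection complexes of the $w_\lambda$ over $\mathbb F$. This gives the last claim. ∎

For $w=\varpi^\nu y$ with $y\in W_H$, put
$$c_B(w)=\#\{\alpha\in\Phi_B\cap\Phi_H:\langle\alpha,yx\rangle<0\},\qquad D_B(w)=h_B(w)+c_B(w)+c_B(1)-N.$$

**Proposition 4.4.** *Let $\mathcal F\in\mathrm{Sat}_\chi$ and $w=\varpi^\nu y\in\widetilde W_H$.*

1. *The complex $C_w^B(\mathcal F)$ is concentrated in degree $D_B(w)$.*
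2. *Its cohomology has a filtration with, for each $\lambda$, at most $\dim V_\lambda(\nu)$ graded pieces that are subquotients of $H^0\sigma_{w_\lambda}(\mathcal F)$, and with no other pieces.*
3. *If $\nu=\lambda$ is dominant and $\sigma_{w_{\lambda'}}(\mathcal F)=0$ for all $\lambda'>\lambda$, then this cohomology is $H^0\sigma_{w_\lambda}(\mathcal F)$, and $\sigma_{w_\lambda}(\mathcal F)$ is concentrated in degree $0$.*

*Proof.* Chains depend only on $H$ and the ray. So Lemma 4.1 also applies to the ordinary affine flag variety of $H$, with $h_B$ replaced by its part $h^H_B$ coming from $\Phi_H$.

Let $Z$ be the intersection, in that flag variety, of the semi-infinite orbit of $w$ with the preimage of $Gr_{H,\lambda}$. Counting points over $\mathbb F_q$ in the recursion (2.1) gives
$$|Z(\mathbb F_q)|=\sum q^{a}(q-1)^r,\qquad 2(a+r)=r+n_H(w')+h_B^H(w),$$
where the sum is over chains from $w$ to elements $w'\in W_H\varpi^\lambda W_H$.

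The variety $Z$ is an $\mathbb A^{c_B(w)}$-bundle over $S_\nu\cap Gr_{H,\lambda}$. The latter has $\dim V_\lambda(\nu)$ irreducible components, each of dimension $\frac12(\dim Gr_{H,\lambda}+\langle2\rho',\nu\rangle)$, where $2\rho'$ is the sum of $\Phi_B\cap\Phi_H$ ([MV], [Zh2, Corollary 2.8]). Also
$$\dim Gr_{H,\lambda}=n_H(w_\lambda)-N,\qquad h^H_B(w)=\langle2\rho',\nu\rangle+c_B(w)-c_B(1).$$
Comparing leading terms, every such chain satisfies
$$r+n_H(w')-n_H(w_\lambda)\le c_B(w)+c_B(1)-N.\tag{4.2}$$
The difference of the two sides is even, and equality holds for exactly $\dim V_\lambda(\nu)$ chains. There are no chains if $V_\lambda(\nu)=0$.

Return to $G$. Each $\sigma_{w_\lambda}(\mathcal F)$ lies in degrees $\le0$. By Lemma 4.1, (3.1) and (4.2), the complex $C_w^B(\mathcal F)$ lies in degrees $\le D_B(w)$, and its cohomology in degree $D_B(w)$ is as described in (2).

We have $D_{B^-}(w)=-D_B(w)$. So (4.1) and Lemma 4.3 give (1) for objects killed by $\ell$. It follows for torsion objects by dévissage, for torsion-free objects by reduction modulo $\ell$, and then in general.

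In (3), only chains ending in $W_H\varpi^\lambda W_H$ contribute. One of them gives equality in (4.2), and the others fall short by at least $2$. Hence the top nonzero cohomology of $C_w^B(\mathcal F)[D_B(w)]$ is that of $\sigma_{w_\lambda}(\mathcal F)$. If the latter complex is nonzero, $w_\lambda$ is maximal among the $w$ with $\sigma_w(\mathcal F)\ne0$. So it is concentrated in degree $0$ by Corollary 4.2. ∎

Call $B$ *adapted* if $\Phi_B\cap\Phi_H=\Phi_H^+$. Fix an adapted $B$, with sum of roots $2\rho$. Then $c_B(1)=N$ and $D_B(\varpi^\nu)=\langle2\rho,\nu\rangle+N$. We define the **weight functors**
$$\mathrm{CT}_\nu(\mathcal F)=H_c^{\langle2\rho,\nu\rangle}(S^B_\nu,\mathcal F[N]),\qquad\mathrm{CT}=\bigoplus_\nu\mathrm{CT}_\nu .$$
The functor $\mathrm{CT}$ is exact by Proposition 4.4(1) and faithful by (3).

**Lemma 4.5.** *For any Borel subgroup $B$ and $\mathcal F,\mathcal G\in\mathcal D$, the complex $C_w^B(\mathcal F*\mathcal G)$ has a finite filtration with graded pieces*
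$$C^B_{w_1}(\mathcal F)\otimes^LC_{w_2}^{w_1^{-1}B}(\mathcal G),\qquad w_1w_2=w.$$
*Let $\xi:X\to\mathbb R$ be injective, linear, and positive on the coroots of $B$. The filtration can be chosen so that the $w_1\in X$ occur in decreasing order of $\xi$.*

*Proof.* Identify the convolution space with $Fl\times Fl$, so that the convolution map is the second projection. We must compute the cohomology of $Fl\times S_w^B$. Stratify the first factor by the preimages $\Sigma_{w_1}$ of the $LU$-orbits in $LG/I$. The closure of $\Sigma_\nu$ meets $\Sigma_{\nu'}$ only if $\nu-\nu'$ is a sum of positive coroots, which gives the claim about the order.

The orbit $S^B_{w_1}$ is closed in $\Sigma_{w_1}$, and we claim that its complement contributes nothing. By (2.1), the $w'$ with $\sigma_{w'}(\mathrm{Av}_t\mathcal F)\neq0$ lie in a finite set independent of $t$. For large $t$, their $J_{x_t}$-orbits lie in the $S^B_{w'}$. By Proposition 2.5, $\mathrm{Av}_t\mathcal F$ then vanishes on the complement. Averaging over $U^+_{x_t}$ computes $C_w^B$, commutes with right convolution, and commutes with restriction to $LU$-stable sets. This proves the claim.

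Finally, Teichmüller expansions in the root groups give a $T$-equivariant section of $LU\to S^B_{w_1}$. It identifies $S^B_{w_1}\times S^B_w$ with $S^B_{w_1}\times S^{w_1^{-1}B}_{w_2}$, and the sheaf with $\mathcal F\boxtimes\mathcal G$. Apply the Künneth formula. ∎

**Proposition 4.6.** *For $\mathcal F,\mathcal G\in\mathrm{Sat}_\chi$, the complex $\mathcal F*\mathcal G$ lies in perverse degrees $\le N$, and its perverse cohomology lies in $\mathrm{Sat}_\chi$. The formula*
$$(\mathcal F\star\mathcal G)[N]={}^p\tau_{\ge-N}\big(\mathcal F[N]*\mathcal G[N]\big)$$
*defines an associative product that is right exact in each variable. If $\mathcal F$ and $\mathcal G$ are torsion-free, then $\mathrm{CT}_\nu(\mathcal F\star\mathcal G)$ has a filtration with graded pieces $\mathrm{CT}_{\nu_1}(\mathcal F)\otimes\mathrm{CT}_{\nu_2}(\mathcal G)$, for $\nu_1+\nu_2=\nu$, in decreasing order of $\xi(\nu_1)$.*

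*Proof.* By Lemma 4.5, $\mathcal F*\mathcal G\in\mathcal D_{\widetilde W_H}$. Left averaging and left equivariance commute with right convolution, and likewise on the other side. So Lemma 4.3 applies to the perverse cohomology of $\mathcal F*\mathcal G$.

The definitions give
$$D_B(w_1)+D_{w_1^{-1}B}(w_2)=D_B(w_1w_2)+2c_B(w_1)-N.\tag{4.3}$$
We have $c_B(w_1)\le N$, and for adapted $B$ equality holds exactly when $w_1\in X$. Since $\mathrm{CT}$ is exact and faithful, this gives the bound on perverse degrees. Associativity and right exactness follow from that bound.

For torsion-free objects, the pieces in Lemma 4.5 are free modules in degrees of a single parity. The last claim follows. ∎

## 5. Endomorphisms of the Weight Functor

In this section we bound the endomorphism algebra of $\mathrm{CT}$. In §7 the bound will be shown to be attained.

Let $\pi$ be a finite set of dominant weights of $\hat H$, closed downward for the dominance order. Let $\mathrm{Sat}_\pi$ be the Serre subcategory of objects whose weights lie in $W_H\pi$. By Proposition 4.4, these are the objects with $\sigma_{w_\lambda}=0$ for $\lambda\notin\pi$.

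The torsion objects of $\mathrm{Sat}_\pi$ have finite length. Let $A_\pi$ be the profinite algebra of endomorphisms of $\mathrm{CT}$ on them. Since $\mathrm{CT}$ is exact and faithful, it identifies these objects with the finite discrete $A_\pi$-modules [Ga, IV.4]. For arbitrary $\mathcal F\in\mathrm{Sat}_\pi$, the algebra acts on $\mathrm{CT}(\mathcal F)=\varprojlim\mathrm{CT}(\mathcal F/\ell^n)$.

**Proposition 5.1.** *The $\Lambda$-module $A_\pi$ is generated by at most $\sum_{\lambda\in\pi}(\dim V_\lambda)^2$ elements. The functor $\mathrm{CT}:\mathrm{Sat}_\pi\to A_\pi\text{-mod}$ is fully faithful, and its image is closed under submodules of finite index.*

*Proof.* Put $A=A_\pi/\ell$. Let $\lambda$ be maximal in $\pi$, and let $e\in A$ be the projection onto $\mathrm{CT}_\lambda$. Let $\mathcal F\in\mathrm{Sat}_\pi$ be killed by $\ell$. By Proposition 4.4(3) and Corollary 4.2,
$$\mathrm{CT}_\lambda(\mathcal F)=\operatorname{Hom}(\Delta_{w_\lambda},\mathcal F),\qquad\mathrm{CT}_\lambda(\mathcal F)^*=\operatorname{Hom}(\mathcal F,\nabla_{w_\lambda}/\ell).$$

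The image of a map from $\Delta_{w_\lambda}$ has $H^0\sigma_w=0$ for $w\ne w_\lambda$, and its $H^0\sigma_{w_\lambda}$ is cyclic. By Proposition 4.4(2), its total weight space has dimension at most $\dim V_\lambda$. By (4.1), the same bound holds for the image of a map to $\nabla_{w_\lambda}/\ell$.

Thus every vector, and every covector, of weight $\lambda$ generates an $A$-module of dimension at most $\dim V_\lambda$. So $Ae$ and $eA$ have dimension at most $\dim V_\lambda$, and $\dim AeA\le(\dim V_\lambda)^2$. We have $A/AeA=A_{\pi\setminus\{\lambda\}}/\ell$. Induction and Nakayama's lemma give the first claim.

The groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ in $\mathcal D$ are finitely generated over $\Lambda$. Hence $\operatorname{Hom}(\mathcal F,\mathcal G)=\varprojlim\operatorname{Hom}(\mathcal F/\ell^n,\mathcal G/\ell^n)$, which gives full faithfulness. A submodule of finite index is the kernel of a map to a torsion object. ∎

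## 6. The Monoidal Structure of CT

In this section we make $\mathrm{CT}\otimes E$ monoidal and show that this structure is compatible with Levi subgroups of rank one.

For a parabolic $P$ with Levi $M$, let $i:Fl_M=LM/(J\cap LM)\to Fl$ be the inclusion. Let $C_P$ be restriction to $LP\cdot J/J$ followed by $!$-pushforward to $Fl_M$. For a Borel subgroup $B'\subset P$ we have $C_w^{B'}=C_w^{B'\cap M}\circ C_P$ when $\dot w\in M(F)$. Write $M_\beta$ for the Levi subgroup with roots $\pm\beta$.

**Lemma 6.1.** *Let $P$ have Levi $M=M_\beta$. There is an exact functor $r_P$ from $\mathrm{Sat}_\chi$ to the Satake category of $(M,\chi)$ such that $C_P(\mathcal F)$ is a shift of $r_P(\mathcal F)$ on each connected component of $Fl_M$.*

*Proof.* By transitivity, $C_P(\mathcal F)$ satisfies the support hypothesis of Lemma 4.3 for $M$. If $\beta\notin\Phi_H$, there is no other hypothesis.

If $\beta\in\Phi_H$, transport $\mathcal F$ on either side to a chamber adjacent to $\ker\beta$, along a short gallery not crossing $\ker\beta$. Each step, or its inverse, is up to shift an average over a root group in $U_P$. So it changes $C_P$ only by a shift. At the end the sheaf is $(L^+M,\chi)$-equivariant on that side. Hence so is the perverse cohomology of $C_P(\mathcal F)$.

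In both cases this cohomology lies in the Satake category of $M$. Now compare Proposition 4.4(1) for $G$ and for $M$. The difference $D_{B'}(\varpi^\nu)-D_{B'\cap M}(\varpi^\nu)$ is constant on components, so only one perverse degree occurs on each component. ∎

Let $T$ act by conjugation. All objects of $\mathcal D$ are equivariant for this action. Put $R=H_T^*(\mathrm{pt},E)$, and let $Q$ be its localization at the nonzero homogeneous elements. We use the localization theorem in the following form. If a subtorus $Z$ has no fixed points on a $T$-variety, then every equivariant complex on that variety is killed by a homogeneous element of $R$ whose restriction to $Z$ is nonzero. If $M$ is the centralizer of $Z$, then $Fl_M$ is open and closed in $Fl^Z$, as one sees from the bundle $Fl\to LG/I$.

For $\mathcal K\in\mathcal D$, let
$$\Psi_\nu(\mathcal K)=H_T^*(i_\nu^!\mathcal K\otimes E)\otimes_RQ$$
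be the localized costalk at $\varpi^\nu$. The map from the equivariant costalk to $H^*_{T,c}(S^B_\nu,\mathcal K\otimes E)$ becomes an isomorphism after inverting the roots. So for $\mathcal F\in\mathrm{Sat}_\chi$ we have
$$\Psi_\nu(\mathcal F[N])=\mathrm{CT}_\nu(\mathcal F)\otimes_\Lambda Q.$$

**Lemma 6.2.** *Let $B,B'$ be adapted. Then $\mathrm{CT}^{B'}_\nu\simeq\mathrm{CT}_\nu^B$ over $\Lambda$, by an isomorphism given inside $\Psi_\nu$ by multiplication by $\prod_{\beta\in\Phi_B\setminus\Phi_{B'}}\beta^{\langle\beta,\nu\rangle}$.*

*Proof.* We may assume that $\Phi_B\setminus\Phi_{B'}=\{\beta\}$, with $\beta\notin\Phi_H$. Let $P$ be generated by $B$ and $B'$. The group $M_\beta$ has no $H$-walls. By Corollary 4.2, $C_P(\mathcal F)$ is a direct sum of extensions by zero from the orbits of the $\varpi^\nu$. By Lemma 4.1, only the summand $\nu$ contributes to the weight $\nu$.

The orbit of $\varpi^\nu$ is an affine space of dimension $|\langle\beta,\nu\rangle|$, on which $T$ acts through $\pm\beta$. It lies in one of the two semi-infinite orbits and meets the other in a point. So the two weight spaces are isomorphic, and inside $\Psi_\nu$ they differ by the Euler class of this affine space. That class is $\beta^{|\langle\beta,\nu\rangle|}$ up to a unit in $\pm p^{\mathbb Z}$, which we absorb into the isomorphism. ∎

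The point $(\varpi^{\nu_1},\varpi^{\nu_1+\nu_2})$ of the convolution space gives an associative family of maps $i_{\nu_1}^!\mathcal K\otimes i_{\nu_2}^!\mathcal K'\to i^!_{\nu_1+\nu_2}(\mathcal K*\mathcal K')$. Composing with truncation gives an associative family of maps of degree zero
$$\mu:\mathrm{CT}(\mathcal F)\otimes\mathrm{CT}(\mathcal G)\otimes Q\to\mathrm{CT}(\mathcal F\star\mathcal G)\otimes Q .$$
The factor in Lemma 6.2 is multiplicative in $\nu$, so $\mu$ does not depend on the adapted Borel subgroup.

**Proposition 6.3.** *Let $\mathcal F,\mathcal G\in\mathrm{Sat}_\chi$ be torsion-free.*

1. *The map $\mu$ comes from an $E$-linear isomorphism $\mathrm{CT}(\mathcal F)_E\otimes\mathrm{CT}(\mathcal G)_E\to\mathrm{CT}(\mathcal F\star\mathcal G)_E$. It splits the filtration of Proposition 4.6.*
2. *Let $P$ have Levi $M_\alpha$, with $\alpha\in\Phi_H$, and contain an adapted Borel subgroup. Then $\mu$ is the composite of the corresponding map for $M_\alpha$ with the map induced by a morphism $r_P\mathcal F\star r_P\mathcal G\to r_P(\mathcal F\star\mathcal G)$ of sheaves with coefficients in $E$.*

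*Proof.* We work over $E$. The matrix entries of $\mu$ have degree zero, and their denominators are products of roots. We show that no root $\beta$ occurs in a denominator.

Put $M=M_\beta$, $Z=(\ker\beta)^\circ$ and $\mathfrak p=(\beta)\subset R$. Choose $P$ with Levi $M$, and put $B'=(B\cap M)U_P$. The orbits $S^B_\nu$ and $S_\nu^{B'}$ have the same $Z$-fixed points. So $\mathrm{CT}_\nu(\mathcal F)$ and $\mathrm{CT}_\nu(r_P\mathcal F)$ span the same $R_{\mathfrak p}$-lattice in $\Psi_\nu$, and likewise for any other object.

Put $\mathcal A=C_P(\mathcal F[N])$, $\mathcal B=C_P(\mathcal G[N])$ and $\mathcal C=C_P((\mathcal F\star\mathcal G)[N])$. The natural maps $i^!\to C_P$ and $i^!\mathcal K*i^!\mathcal K'\to i^!(\mathcal K*\mathcal K')$ give $T$-equivariant morphisms
$$\mathcal A*\mathcal B\xleftarrow{\ a\ }i^!\mathcal F[N]*i^!\mathcal G[N]\xrightarrow{\ b\ }\mathcal C .$$

The convolution space of $M$ is open and closed in the $Z$-fixed locus of the convolution space of $G$. It is the whole $Z$-fixed locus of the convolution space of $P$. Compare the source and target of $a$ with $i^*\mathcal F[N]*i^*\mathcal G[N]$. The localization theorem shows that the cone of $a$ is killed by a homogeneous $\delta\notin\mathfrak p$. Hence there is an equivariant morphism $\varphi:\mathcal A*\mathcal B\to\mathcal C[\deg\delta]$ with $\varphi a=\delta b$.

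The costalk maps are transitive for $T\subset M\subset G$. Therefore
$$\delta\,\mu(u\otimes u')=\varphi(\tilde\mu(u\otimes u'))\tag{6.1}$$
for $u\in\mathrm{CT}_{\nu_1}(r_P\mathcal F)$ and $u'\in\mathrm{CT}_{\nu_2}(r_P\mathcal G)$. Here $\tilde\mu(u\otimes u')\in\Psi_\nu(\mathcal A*\mathcal B)$ is the costalk product for $M$, and $\nu=\nu_1+\nu_2$.

The connected group $Z$ acts trivially on $LM$, and $\mathcal A,\mathcal B,\mathcal C$ are sums of shifted perverse sheaves. So their equivariant structures come from the one-dimensional torus $T/Z$. Thus $\tilde\mu(u\otimes u')$ lies in
$$H^*_{T/Z,c}(S_\nu^{B\cap M},\mathcal A*\mathcal B)[\beta^{-1}].$$
By Lemma 4.5 and (4.3) for $M$, the module before inverting $\beta$ is free over $E[\beta]$, with generators of degree at most $\deg u+\deg u'$. An element of that degree has no denominator. By (6.1), $\mu$ preserves the $R_{\mathfrak p}$-lattices.

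So the entries of $\mu$ lie in $R$ and have degree zero. They are therefore constants.

The costalk at $(\varpi^{\nu_1},\varpi^\nu)$ maps into the step of the filtration in Lemma 4.5 that contains this point. On the graded piece it induces the Künneth map. So $\mu$ is triangular with identity maps on the diagonal. This proves (1).

For (2), we may take $B'=B\subset P$ by Lemma 6.2. Restrict the equivariance in (6.1) to $Z$. Then $\varphi$ becomes a sum of non-equivariant morphisms multiplied by elements of $H_Z^*(\mathrm{pt})$. The weight cohomology of $\mathcal C$ lies in a single degree, so only the morphisms $\varphi_j:\mathcal A*\mathcal B\to\mathcal C$ of degree zero contribute to (6.1). By Proposition 4.6 for $M$, they factor through the top perverse cohomology $r_P\mathcal F\star r_P\mathcal G$. Apply a linear form on $H_Z^{\deg\delta}(\mathrm{pt})$ that takes $\delta|_Z$ to $1$. This gives a linear combination of the $\varphi_j$ with the required property. ∎

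We now use the following known case of Theorem 1.1.

**Theorem 6.4** ([Yu], building on [Zh2])**.** *Let $M$ have semisimple rank one. The total weight functor identifies $P_{L^+M}(Gr_M,\Lambda)$ with $\operatorname{Rep}_\Lambda(\hat M)$ as a monoidal category, and the weight functors with the $\hat T$-weight spaces. Over $E$, its monoidal structure is induced by the Künneth isomorphism in equivariant cohomology.*

The Künneth isomorphism commutes with restriction to $T$-fixed points; see [Zh1, §5.3]. The map from the costalk at one fixed point to the stalk at another is zero. Hence this monoidal structure is our $\mu$ for $M$, up to signs that are constant on connected components.

Let $\alpha$ be a simple root of $\Phi_H^+$. Choose an adapted Borel subgroup for which $\alpha$ is simple, and let $P$ be the corresponding parabolic with Levi $M=M_\alpha$. Since $\chi$ extends to $LM$, tensoring with its inverse identifies the Satake category of $(M,\chi)$ with $P_{L^+M}(Gr_M,\Lambda)$. Lemmas 6.1 and 6.2 and Proposition 6.3(2) now give the following.

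**Corollary 6.5.** *For each simple $\alpha\in\Phi_H^+$, the group scheme $\hat M_\alpha$ over $\Lambda$ acts naturally on $\mathrm{CT}(\mathcal F)$, extending the action of $\hat T$. The isomorphism $\mu$ is $\hat M_\alpha$-equivariant.*

## 7. Tannakian Construction

In this section we assemble the rank one actions into an action of $\hat H$, prove that $\mu$ is integral, and describe the Satake category by a bialgebra.

**Proposition 7.1.** *For torsion-free $\mathcal F$, the actions of $\hat T$ and the $\hat M_\alpha$ on $\mathrm{CT}(\mathcal F)$ extend uniquely to an action of $\hat H$ over $\Lambda$. Moreover $\mathrm{CT}(\mathrm{IC}_\lambda)_E\simeq V_\lambda$.*

*Proof.* After adding direct summands, we may assume that the weights of $\mathcal F$ generate $X$. Let $\Gamma\subset GL(\mathrm{CT}(\mathcal F)_E)$ be the connected algebraic group generated by $\hat T$ and the $\hat M_\alpha$.

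The $\Lambda$-points of these groups act by natural automorphisms of $\mathrm{CT}$. They therefore define elements of every $A_\pi$, and they generate a dense subgroup of $\Gamma$. There is a constant $c$ such that $\mathcal F^{\star j}\in\mathrm{Sat}_{\pi_n}$ for $1\le j\le n$, where $\pi_n$ consists of the dominant weights of norm at most $cn$.

By Corollary 6.5, a polynomial function of degree at most $n$ on $\Gamma$ is the sum of a constant and a linear form on $A_{\pi_n}\otimes E$. By Proposition 5.1 and Weyl's dimension formula, the space of these functions has dimension $O(n^{\dim T+2N})$. Hence $\dim\Gamma\le\dim\hat H$.

On the other hand, $\operatorname{Lie}\Gamma$ contains $\operatorname{Lie}\hat T$ and the nonzero Chevalley generators $e_\alpha,f_\alpha$ of the $\hat M_\alpha$. Conjugating by simple reflections, it contains a nonzero vector of each weight that is a root of $\hat H$. By the dimension bound it has no other nonzero weights. Thus $[e_\alpha,f_\beta]=0$ for distinct simple roots $\alpha,\beta$.

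On a finite-dimensional module, the Serre relations now follow from the representation theory of $\mathfrak{sl}_2$. So $\hat H_E$ acts. The lattice $\mathrm{CT}(\mathcal F)$ is graded and is stable under the divided powers of the $e_\alpha$ and $f_\alpha$. It is therefore an $\hat H$-module over $\Lambda$ [Ja, II.1].

Finally, $\mathrm{IC}_\lambda$ is a quotient of $\Delta_{w_\lambda}$. By Proposition 4.4, $\mathrm{CT}(\mathrm{IC}_\lambda)_E$ has highest weight $\lambda$ and dimension at most $\dim V_\lambda$. So it is $V_\lambda$. ∎

**Proposition 7.2.** *For torsion-free $\mathcal F,\mathcal G$, the map $\mu$ restricts to an isomorphism $\mathrm{CT}(\mathcal F)\otimes_\Lambda\mathrm{CT}(\mathcal G)\to\mathrm{CT}(\mathcal F\star\mathcal G)$.*

*Proof.* Regard the source $L$ and the target $L'$ as lattices in one vector space $V$. Grade $V$ by the weight $\nu_1$ of the first factor. By Proposition 6.3(1), $L$ and $L'$ have the same associated graded for the filtration by the subspaces $V_{\xi\ge r}$.

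Let $w_0$ be the longest element of $W_H$. The form $-w_0\xi$ is positive on the coroots of some adapted Borel subgroup. By Lemma 6.2, the same statement therefore holds for $-w_0\xi$. A representative of $w_0$ in $\hat H(\Lambda)$ preserves both lattices, so it holds for $-\xi$ as well.

For each $r$, consider the injection
$$L'\cap V_{\xi<r}\to L'/(L'\cap V_{\xi\ge r}).$$
By the two statements about associated gradeds, both sides have the same determinant lattice as $L\cap V_{\xi<r}$. So the injection is an isomorphism. Thus $L'$ is graded, and hence $L'=L$. ∎

**Proposition 7.3.** *The algebra $A_\pi$ is free over $\Lambda$, and $\mathrm{Sat}_\pi$ is equivalent to the category of finitely generated $A_\pi$-modules. The coalgebra $B(\Lambda)=\varinjlim_\pi\operatorname{Hom}_\Lambda(A_\pi,\Lambda)$ is a sub-bialgebra of $\Lambda[\hat H]$.*

*Proof.* By Proposition 7.1, $A_\pi\otimes E$ surjects onto $\prod_{\lambda\in\pi}\operatorname{End}(V_\lambda)$. By Proposition 5.1, this map is an isomorphism and $A_\pi$ is free.

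So the regular module is isomorphic to a submodule of finite index in $\bigoplus_{\lambda\in\pi}\mathrm{CT}(\mathrm{IC}_\lambda)^{\dim V_\lambda}$. It therefore lies in the image of $\mathrm{Sat}_\pi$. Taking cokernels, so does every finitely generated module.

It follows that $B(\Lambda)\subset E[\hat H]$ is the span of the matrix coefficients of the lattices $\mathrm{CT}(\mathcal F)$. It lies in $\Lambda[\hat H]$ by Proposition 7.1. It contains $1$ because of $\mathrm{IC}_0$, and it is closed under products by Proposition 7.2. ∎

In particular, $\mathrm{Sat}_\chi$ is the category of finitely generated $B(\Lambda)$-comodules, and every object is a quotient of a torsion-free one.

## 8. Identification of Group Schemes

It remains to show that $B(\Lambda)$ is all of $\Lambda[\hat H]$. As in [PY] and [FS], this comes down to faithfulness on the special fibre.

**Proposition 8.1.** *We have $B(\Lambda)=\Lambda[\hat H]$.*

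*Proof.* Let $\mathcal F$ be a finite direct sum of sheaves $\mathrm{IC}_\lambda$. Choose the highest weights so that they generate $X$, and so that for each simple $\alpha\in\Phi_H^+$ one of them has $\langle\alpha,\lambda\rangle=2$. If $\kappa$ is the determinant of the $\hat H$-module $\mathrm{CT}(\mathcal F)$, add the summand $\mathrm{IC}_{-\kappa}$. We obtain a homomorphism $\hat H\to SL(\mathrm{CT}(\mathcal F))$.

Let $\langle\alpha,\lambda\rangle=2$, and let $u$ be a basis of $\mathrm{CT}_\lambda(\mathrm{IC}_\lambda)$. Then $e_\alpha f_\alpha u=2u$. As $\Lambda$ is unramified, $2\notin\ell^2\Lambda$. So $e_\alpha$ and $f_\alpha$ do not both vanish modulo $\ell$. By Weyl group conjugation, no root vector vanishes modulo $\ell$.

The Lie algebra of the kernel on the special fibre is $\hat T$-stable. It contains no root vector, and it meets $\operatorname{Lie}\hat T$ trivially because the weights generate $X$. So the kernel is étale. Being normal, it is central. It then lies in $\hat T$, so it is trivial.

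The generic kernel is also trivial. Thus the homomorphism is a monomorphism, and so it is a closed immersion because $\hat H$ is reductive [Co, Theorem 5.3.5]. Therefore the matrix coefficients of $\mathrm{CT}(\mathcal F)$ generate $\Lambda[\hat H]$ as an algebra. They lie in the subalgebra $B(\Lambda)$. ∎

We can now prove Theorem 1.1 in a more precise form.

**Theorem 8.2.** *The functor $\mathrm{CT}$ induces monoidal equivalences*
$$(\mathrm{Sat}_\chi(\Lambda),\star)\simeq(\operatorname{Rep}_\Lambda(\hat H),\otimes),\qquad(\mathrm{Sat}_\chi(\mathbb F),\star)\simeq(\operatorname{Rep}_{\mathbb F}(\hat H),\otimes).$$
*The unit is $\mathrm{IC}_0$, respectively $\mathrm{IC}_0/\ell$, and $\mathrm{CT}_\nu$ corresponds to the weight space of weight $\nu$.*

*Proof.* Propositions 7.3 and 8.1 give the equivalence of abelian categories over $\Lambda$. On torsion-free objects, $\mu$ is an associative natural isomorphism of $\hat H$-modules by Corollary 6.5 and Proposition 7.2.

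Both products are right exact, and every object has a presentation by torsion-free objects. So $\mu$ extends uniquely to all objects. Restricting to objects killed by $\ell$ gives the statement over $\mathbb F$. ∎

*Proof of Corollary 1.2.* The hypothesis says that $\Phi_H=\Phi_L$ and $\widetilde W_\chi=\widetilde W_H$. A general point $x_0$ of $\bigcap_{\alpha\in\Phi_L}\ker\alpha$ lies on no other wall. Let $K=K_{x_0}$ be given by Proposition 2.2(2), and take $x\in\mathbf a$ near $x_0$.

The quotient $K/J$ is the flag variety of $L$, which has dimension $N$ and vanishing $H^1$. So the $(K,\chi)$-biequivariant perverse sheaves form a Serre subcategory of the heart of $\mathcal D$. It contains the $\mathrm{IC}_\lambda$, which are the intersection complexes of the double cosets $K\varpi^\lambda K$. It is contained in $\mathrm{Sat}_\chi$ by Proposition 2.5 and Lemma 4.3. So the two categories coincide.

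Convolution over $J$ is an iterated extension of copies of convolution over $K$, tensored with the $H^{2j}(K/J)[N-2j]$. Hence $\star$ is the zeroth perverse cohomology of convolution over $K$, which is the usual integral convolution product. Now apply Theorem 8.2. ∎
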